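\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{ex}[thm]{Example}
\newtheorem{notn}[thm]{Notation}
\newtheorem{convention}[thm]{Convention}

\newcommand{\cat}{\mathbf}
\newcommand{\Dieu}{\cat{Dieu}}
\newcommand{\Hopf}{\cat{Hopf}}
\newcommand{\Coalg}{\cat{Coalg}}
\newcommand{\CAlg}{\cat{CAlg}}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathbb H}
\newcommand{\WW}{\mathbb W}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\map}{map}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Tot}{Tot}
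\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Free}{Free}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator*{\colim}{colim}

\begin{document}

\title[Abelian Hopf-Galois extensions]{Abelian Hopf-Galois extensions of ring spectra:\\ Dieudonn\'e theory and classification}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hopf-Galois extension of commutative ring spectra is a torsor for a Hopf algebra over the sphere spectrum. The standard examples are Thom spectra such as $MU$, for which the Hopf algebra is a spherical group ring.

We determine all connected, bicommutative Hopf algebras over the sphere spectrum. Their $\infty$-category is equivalent to that of connected spectra $M$ equipped with one map $M\to M^\wedge_p$ for each prime $p$. No relations, higher coherences or finiteness conditions are imposed. We then classify the connective Hopf-Galois extensions of any connective commutative ring spectrum with respect to the simply connected Hopf algebras of this kind. When the Hopf algebra has free homology of finite type, every such extension becomes a Thom spectrum after unramified base change and $p$-completion.
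\end{abstract}


\maketitle

\tableofcontents

\section*{Introduction}

Our aim is to classify the abelian Hopf-Galois extensions of commutative ring spectra, under a connectivity hypothesis, along with the Hopf algebras that govern them. Hopf-Galois extensions of ring spectra were defined by Rognes \cite{rognes}, and Hess \cite{hess} developed the notion in monoidal model categories. We use the following homotopy coherent version. Here $S$ is the sphere spectrum and $\CAlg$ is the $\infty$-category of commutative ring spectra.

\begin{defn}\label{defn:hg}
A \emph{Hopf algebra} is a cogroup object $H$ in $\CAlg$, and an \emph{abelian Hopf algebra} is a commutative (i.e., $E_\infty$) cogroup object. We call $H$ \emph{connected} if its augmentation ideal $\ol H$ is $1$-connective, and \emph{simply connected} if $\ol H$ is $2$-connective.

An \emph{$H$-comodule algebra} $B$ is a cosimplicial commutative algebra $B^\bullet$ over the cobar construction $H^{\otimes\bullet}$, with $B^0=B$, whose structure maps are all base changes. Thus $B^n\simeq B\otimes H^{\otimes n}$. Its \emph{homotopy coinvariants} are $B^{hco\,H}=\Tot B^\bullet$.

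Let $A\in\CAlg$ be connective. A \emph{connective $H$-Hopf-Galois extension} of $A$ is a connective $H$-comodule algebra $B$ with an equivalence $A\simeq B^{hco\,H}$, such that the Galois map $B\otimes_AB\to B\otimes H$ is an equivalence. These extensions form a space $\Gal_H(A)$.
\end{defn}

\begin{ex}
Let $X$ be a $2$-connective spectrum. The Thom spectrum of an infinite loop map $\Omega^\infty X\to BGL_1A$ is a Hopf-Galois extension of $A$ for the group ring $S[\Omega^\infty X]$. This includes $S\to MU$, the example that motivates both \cite[Chapter 12]{rognes} and \cite{hess}. See also \cite{beardsley}.
\end{ex}

\begin{ex}
Coning off a map $\Sigma^{-1}X\to A$ in commutative $A$-algebras produces a Hopf-Galois extension for the free commutative ring spectrum $\Sym(X)$, with primitive comultiplication.
\end{ex}

These two families are the analogues of Kummer and Artin-Schreier extensions. To see what else exists, one must first find the Hopf algebras over $S$. An abelian Hopf algebra carries two interacting $E_\infty$-structures, but it turns out to be determined by very little data.

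\begin{defn}
A \emph{Dieudonn\'e spectrum} is a spectrum $M$ together with a map $\psi_p:M\to M^\wedge_p$ for every prime $p$.
\end{defn}

\begin{mainthm}\label{thm:A}
The spectrum of indecomposables of a connected abelian Hopf algebra $H$ underlies a natural Dieudonn\'e spectrum $\DD(H)$. The functor $\DD$ is an equivalence from the $\infty$-category of connected abelian Hopf algebras to that of $1$-connective Dieudonn\'e spectra.
\end{mainthm}

The group ring $S[\Omega^\infty X]$ corresponds to $X$ with each $\psi_p$ the completion map, and $\Sym(X)$ corresponds to $X$ with each $\psi_p$ zero. Theorem \ref{thm:A} leads to the classification of extensions.

\begin{mainthm}\label{thm:B}
Every connective $A\in\CAlg$ has an associated Dieudonn\'e spectrum $\WW(A)$ such that, for all simply connected abelian Hopf algebras $H$,
$$\Gal_H(A)\simeq\Map_{\Dieu}\big(\DD(H),\Sigma\WW(A)\big).$$
Moreover $\Omega^{\infty+3}\WW(A)\simeq\Omega^{\infty+3}\big(A\times\prod_p\prod_{k\geq1}A^\wedge_p\big)$.
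\end{mainthm}

The last theorem says that abelian extensions whose homology resembles that of $MU$ must arise from the Thom construction. Given a prime $p$, choose a tower $E_1\to E_2\to\cdots$ of finite \'etale $S_{(p)}$-algebras with $\pi_0(E_m)/p=\FF_{p^{m!}}$, and let $E$ be its colimit.

\begin{mainthm}\label{thm:C}
Let $A\to B$ be a connective $H$-Hopf-Galois extension, where $H$ is simply connected and abelian, and each integral homology group of $H$ is free of finite rank. For every prime $p$ there exist an infinite loop map $f:G\to BGL_1(E\otimes A)$, a map $E[G]\to E\otimes H$ of Hopf algebras over $E$, and a compatible map of comodule algebras
$$Mf\to E\otimes B$$
under $E\otimes A$, such that the last two maps are equivalences after $p$-completion. If $A=S$, then $B$ and $H$ have the same integral homology, so the homological hypothesis can be checked on $B$.
\end{mainthm}

Over a perfect field, connected graded bicommutative Hopf algebras were classified by Schoeller \cite{schoeller}, in terms of modules with two operators $F$ and $V$. Goerss's treatment of Hopf algebras with a lift of the Verschiebung \cite{goerss}, which proceeds through their indecomposables, is the nearest algebraic relative of Theorem \ref{thm:A}. Over the sphere, the earlier results known to us concern particular Hopf algebras. Carmeli, Nikolaus and Yuan \cite{cny} compute the ring maps between spherical group rings of finitely generated abelian groups, and Glasman and Lawson \cite{glasman-lawson} study stable power operations, i.e., endomorphisms of the additive group.

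The operator $\psi_p$ is the coalgebra Frobenius of Nikolaus \cite{nikolaus-icm}, \cite{nikolaus-segal}. It is dual to the Frobenius used by Yuan \cite{yuan} to model simply connected finite complexes. The analysis of coalgebra spectra one arity at a time, by means of Tate constructions, is modeled on work of Heuts \cite{heuts}. The deepest input is the Segal conjecture for smash powers, proved by Bergsaker and Rognes \cite{bergsaker-rognes}.

Section 1 shows that coalgebras and Dieudonn\'e spectra agree in a stable range. In section 2 we move an arbitrary Hopf algebra into that range by iterating the bar construction, and so prove Theorem \ref{thm:A}. Section 3 contains the proofs of Theorems \ref{thm:B} and \ref{thm:C}, followed by examples that test the hypotheses of the latter. The connectivity estimate on which section 1 rests is established in the appendix.

\begin{notn}
We work with $\infty$-categories \cite{lurie-ha}, writing $\Map$ for mapping spaces and $\map$ for mapping spectra. A map is \emph{$k$-connective} if its fibers are. A spectrum $Y$ has \emph{dimension $\leq d$} if it has a bounded below CW-structure with no cells above dimension $d$. In that case $\map(Y,Z)$ is $(k-d)$-connective whenever $Z$ is $k$-connective. We put $X^\wedge=\prod_pX^\wedge_p$. This functor preserves connectivity.
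\end{notn}

\section{Homotopy theory of coalgebras}

We attach a Dieudonn\'e spectrum to each bounded below coalgebra and estimate how much information is lost in doing so.

\subsection{Dieudonn\'e spectra}

The $\infty$-category $\Dieu$ of Dieudonn\'e spectra is the lax equalizer of the identity functor of spectra and $(-)^\wedge$. By \cite[Proposition II.1.5]{ns}, it is stable and presentable, its forgetful functor to spectra is conservative and preserves colimits, and
\begin{equation}\label{eqn:map}
\map_{\Dieu}(Y,M)\simeq\fib\Big(\map(Y,M)\xrightarrow{\,f\mapsto\psi f-f^\wedge\psi\,}\map(Y,M^\wedge)\Big),
\end{equation}
where $\psi=(\psi_p)_p$. Connectivity and dimension refer to underlying spectra.

\begin{lem}\label{lem:cells}
If $M\in\Dieu$ is $c$-connective, there is a map $Y\to M$ in $\Dieu$ with $(c+1)$-connective cofiber such that $Y$ is, as a spectrum, a wedge of $c$-spheres.
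\end{lem}

\begin{proof}
Choose a map of spectra $f:Y\to M$ from a wedge of $c$-spheres that is onto on $\pi_c$. The cofiber of $f^\wedge$ is $(c+1)$-connective, so $\psi f:Y\to M^\wedge$ lifts to a map $Y\to Y^\wedge$.
\end{proof}

\subsection{Coalgebras and their Frobenius maps}

\begin{convention}
A \emph{coalgebra} is a bounded below spectrum with a cocommutative (i.e., $E_\infty$) comultiplication, without counit. Coalgebras form an $\infty$-category $\Coalg$. The functor $X\mapsto S\oplus X$ identifies them with the coaugmented, counital ones \cite[Proposition 5.4.4.10]{lurie-ha}.
\end{convention}

For every bounded below spectrum $X$, the Tate diagonal induces an equivalence $X^\wedge_p\simeq(X^{\otimes p})^{tC_p}$ \cite[Theorem III.1.7]{ns}. If $X$ is a coalgebra, with $p$-fold comultiplication $\delta_p$, then the composites
$$\psi_p:X\xrightarrow{\delta_p}(X^{\otimes p})^{hC_p}\to(X^{\otimes p})^{tC_p}\simeq X^\wedge_p$$
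make $X$ into a Dieudonn\'e spectrum. This defines a functor $\Coalg\to\Dieu$.

It is convenient to regard coalgebras as algebras. Let $\cat S$ be a small, full, stable, symmetric monoidal subcategory of spectra that contains the spectra under discussion, and let $\cat D=\operatorname{Ind}(\cat S^{op})$. Then $\cat D$ is stable and presentably symmetric monoidal. The Yoneda embedding $X\mapsto X^\sharp$ of $\cat S^{op}$ is fully faithful, exact and symmetric monoidal. Coalgebra structures on $X$ are therefore the same as nonunital commutative algebra structures on $X^\sharp$, and coalgebra maps $Y\to X$ are the same as algebra maps $X^\sharp\to Y^\sharp$. We write $\PP$ for the free nonunital commutative algebra functor.

\begin{lem}\label{lem:limits}
A coaugmented cosimplicial coalgebra $X\to X^\bullet$ is a limit diagram in $\Coalg$ provided that $X^{\otimes k}\to\Tot\big((X^\bullet)^{\otimes k}\big)$ is an equivalence of spectra for all $k\geq1$.
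\end{lem}

\begin{proof}
The bar resolution of $X^\sharp$ expresses $\Map_{\Coalg}(Y,X)$, naturally in $X$, as the totalization of the spaces $\Map_{\cat D}(\PP^{\circ s}X^\sharp,Y^\sharp)$. Each of these is naturally a limit of spaces of the form $\Map(Y,X^{\otimes k})$.
\end{proof}

\subsection{The stable range}

For a finite lattice $L$, with extreme elements $\hat0$ and $\hat1$, let $K(L)$ be the pointed space obtained from the nerve of $L$ by collapsing all chains that omit $\hat0$ or $\hat1$. Let $K_n=K(\Pi_n)$, where $\Pi_n$ is the lattice of partitions of $\underline n=\{1,\dots,n\}$. This is a $\Sigma_n$-complex of dimension $n-1$. For $n\geq2$ its $1$-skeleton is the circle given by the chain $\hat0<\hat1$.

\begin{defn}
Put $K_n'=K_n$ if $n$ is composite. If $p$ is prime, let $K_p'$ be the mapping cone of $(\Sigma_p/C_p)_+\wedge S^1\to S^1\subset K_p$. For $n\geq2$ and a spectrum $X$, set
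$$L_n(X)=\map(K_n',X^{\otimes n})^{h\Sigma_n}.$$
\end{defn}

The following estimate is proved in the appendix. The bound is independent of $n$.

\begin{prop}\label{prop:estimate}
If $X$ is $c$-connective, with $c\geq1$, then $L_n(X)$ is $(2c-2)$-connective for all $n\geq2$.
\end{prop}

\begin{thm}\label{thm:range}
Let $c\geq1$.
\begin{enumerate}
\item Every $c$-connective Dieudonn\'e spectrum of dimension $\leq2c-1$ underlies a coalgebra.
\item If $X$ is a $c$-connective coalgebra and $Y$ is a coalgebra of dimension $\leq d$, then
$$\Map_{\Coalg}(Y,X)\to\Map_{\Dieu}(Y,X)$$
is $(2c-d-3)$-connective.
\end{enumerate}
\end{thm}

\begin{proof}
We use filtered nonunital commutative algebras $P=(F_1P\to F_2P\to\cdots)$ in $\cat D$, with respect to Day convolution. The functors $|P|=\colim F_nP$ and $\gr P$ preserve free algebras and colimits of algebras. To \emph{attach a cell} along a map $g:Z\to F_nP$ is to form the pushout of $0\leftarrow\PP(Z)\to P$, with $Z$ placed in filtration $n$. Since all filtration degrees are positive, this leaves $F_iP$ unchanged for $i<n$ and replaces $F_nP$ by the cofiber of $g$.

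\emph{Step 1: a first approximation.} Let $X$ be a $c$-connective spectrum equipped with maps $\delta_p:X\to(X^{\otimes p})^{hC_p}$ for all primes $p$. Put $J=X^\sharp$, so that $\delta_p$ corresponds to a map $m_p:(J^{\otimes p})_{hC_p}\to J$. Place $J$ in filtration $1$. Let $P_1$ be obtained from $\PP(J)$ by attaching, for each prime $p$, a cell along the difference between the $p$-fold product and $m_p$, both viewed as maps $(J^{\otimes p})_{hC_p}\to F_p\PP(J)$.

For any coalgebra $Y$, an algebra map $|P_1|\to Y^\sharp$ then consists of a map of spectra $f:Y\to X$ and, for each $p$, a homotopy $\delta_pf\simeq(f^{\otimes p})^{hC_p}\delta_p$.

\emph{Step 2: the remaining cells.} Put $G_1=\gr P_1$. For $n\geq2$, let $V_n$ be the weight $n$ part of $G_{n-1}$, and obtain $G_n$ from $G_{n-1}$ by attaching a cell along the identity of $V_n$. The colimit $G_\infty$ is concentrated in weight $1$, so it is the algebra $J$ with trivial multiplication. We claim that
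\begin{equation}\label{eqn:cells}
\Sigma V_n\simeq(K_n'\otimes J^{\otimes n})_{h\Sigma_n},\quad\text{whence}\quad\map(\Sigma V_n,Y^\sharp)\simeq\map\big(Y,L_n(X)\big).
\end{equation}

Let $Q$ denote the derived indecomposables. By construction, $\Sigma V_n$ is the weight $n$ part of the cofiber of $QG_1\to QG_\infty$. The bar resolution identifies $QG_\infty$ with the realization of $\PP^{\circ\bullet}J$. The summands of weight $n$ in $\PP^{\circ s}J$ are indexed by chains $\hat0=\lambda_0\leq\dots\leq\lambda_s=\hat1$ in $\Pi_n$, and the realization in weight $n$ is $(K_n\otimes J^{\otimes n})_{h\Sigma_n}$ (cf.\ \cite{ching}).

On the other hand, $m_p$ vanishes on the associated graded, so $G_1$ is obtained from $\PP(J)$ by coning off the $p$-fold products. In weights $\geq2$, the object $QG_1$ thus consists of $\Sigma(J^{\otimes p})_{hC_p}$ in each prime weight $p$. The $1$-skeleton of the bar resolution is obtained from $\PP(J)$ by coning off $(J^{\otimes n})_{h\Sigma_n}$ for all $n\geq2$, and $G_1\to G_\infty$ factors through it in the evident way. In weight $p$, the map $QG_1\to QG_\infty$ is therefore induced by $(\Sigma_p/C_p)_+\wedge S^1\to K_p$. This proves (\ref{eqn:cells}).

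Suppose now that $P_{n-1}$ is a filtered algebra under $P_1$ with $\gr P_{n-1}\simeq G_{n-1}$. There is a cofiber sequence
\begin{equation}\label{eqn:split}
J\to F_nP_{n-1}\to V_n.
\end{equation}
Given a retraction $F_nP_{n-1}\to J$, we attach a cell along its fiber and obtain $P_n$ with $\gr P_n\simeq G_n$. If this can be done for all $n$, then $J\to\colim|P_n|$ is an equivalence in $\cat D$.

\emph{Step 3: proof of (1).} Let $X$ be the given Dieudonn\'e spectrum. The fiber $(X^{\otimes p})_{hC_p}$ of $(X^{\otimes p})^{hC_p}\to(X^{\otimes p})^{tC_p}$ is $2c$-connective, so each $\psi_p$ lifts to a map $\delta_p$. By (\ref{eqn:cells}), the obstruction to splitting (\ref{eqn:split}) lies in $\pi_{-2}\map(X,L_n(X))$. This spectrum is $(-1)$-connective by Proposition \ref{prop:estimate}. Hence all the $P_n$ exist, and their colimit gives an algebra structure on $J$. The map from $|P_1|$ shows that the corresponding coalgebra has $p$-fold comultiplications $\delta_p$.

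\emph{Step 4: proof of (2).} Let $\delta_p$ be the $p$-fold comultiplication of $X$. The identity of $X$ defines an algebra map $|P_1|\to J$. An extension of it to $|P_{n-1}|$ provides a retraction in (\ref{eqn:split}), and if we use this retraction to define $P_n$, then the map extends further to $|P_n|$. Thus $J\simeq\colim|P_n|$ as an algebra, and
$$\Map_{\Coalg}(Y,X)\simeq\lim_n\Map(|P_n|,Y^\sharp),$$
where the spaces on the right are spaces of algebra maps.

The $n$th term is the fiber of a map from the preceding term to $\Map_{\cat D}(V_n,Y^\sharp)$, which is $(2c-d-1)$-connective by (\ref{eqn:cells}) and Proposition \ref{prop:estimate}. The maps in the tower are therefore $(2c-d-2)$-connective, and the map from its limit to $\Map(|P_1|,Y^\sharp)$ is $(2c-d-3)$-connective. Finally, compare Step 1 with (\ref{eqn:map}). Since $(X^{\otimes p})_{hC_p}$ is $2c$-connective, the map $\Map(|P_1|,Y^\sharp)\to\Map_{\Dieu}(Y,X)$ is $(2c-d-1)$-connective.
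\end{proof}

\section{Abelian Hopf algebras}

We show that suspension is fully faithful on connected abelian Hopf algebras. The estimate of Theorem \ref{thm:range} can then be applied to arbitrarily high suspensions, and it becomes an equivalence.

\subsection{The Dieudonn\'e functor}

Let $k\in\CAlg$ be connective. The suspension of an augmented commutative $k$-algebra $R$ is the bar construction $\Sigma R=k\otimes_Rk$. Its indecomposables are
$$Q(R)\simeq\colim_n\Sigma^{-n}\ol{\Sigma^nR}.$$
The functor $Q$ preserves colimits, sends a free algebra to its module of generators, and sends $k[\Omega^\infty X]$ to $k\otimes X$ for connective $X$ \cite{basterra-mandell}. The next facts are standard.

\begin{lem}\label{lem:hurewicz}
Suppose that $\ol R$ is $c$-connective, with $c\geq1$.
\begin{enumerate}
\item The spectrum $\ol{\Sigma R}$ is $(c+1)$-connective, and $\ol R\to Q(R)$ is $2c$-connective.
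\item If $N$ is a bounded below $R$-module and $N\otimes_Rk=0$, then $N=0$.
\item A map $R\to R'$ of connected augmented algebras is an equivalence, or a mod $p$ equivalence, if $Q(R)\to Q(R')$ is one.
\end{enumerate}
\end{lem}

\begin{proof}
The skeletal filtration of $\Sigma R$ has quotients $(\Sigma\ol R)^{\otimes n}$, so $\ol R\to\Sigma^{-1}\ol{\Sigma R}$ is $2c$-connective. Iteration gives (1). For (2), consider the lowest homotopy group of $N$. If $Q(R)\simeq Q(R')$, then $R'\otimes_Rk$ has no indecomposables, so it equals $k$ by (1), and $R\simeq R'$ by (2). For the mod $p$ statement, tensor first with $H\FF_p$.
\end{proof}

Let $\Hopf$ denote the $\infty$-category of connected abelian Hopf algebras. By Lemma \ref{lem:hurewicz}(3), the shear map of a connected bialgebra is automatically invertible. Hence $\Hopf$ can be described either as the connected cocommutative comonoids in $\CAlg$ or as the connected commutative monoids in counital cocommutative coalgebras \cite[\S3.3]{lurie-ell}.

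The first description shows that $\Hopf$ is additive, with zero object $S$ and biproduct $\otimes$, and that it has all colimits, computed in $\CAlg$. The second shows that the functor $\Hopf\to\Coalg$, $H\mapsto\ol H$, preserves finite products and reflects limits. It also provides, for each $1$-connective coalgebra $Y$, a Hopf algebra $\Free(Y)$ with
$$\Map_{\Hopf}(\Free(Y),H)\simeq\Map_{\Coalg}(Y,\ol H).$$
The algebra underlying $\Free(Y)$ is $\Sym(Y)$, because colimits and tensor products of counital coalgebras are computed in spectra.

\begin{defn}
For $H\in\Hopf$, set
$$\DD(H)=\colim_n\Sigma^{-n}\ol{\Sigma^nH}\in\Dieu.$$
The transition maps are the assembly maps of the pointed functor $\Hopf\to\Coalg\to\Dieu$.
\end{defn}

The spectrum underlying $\DD(H)$ is $Q(H)$. Consequently $\DD$ preserves colimits. There is a natural map $\ol H\to\DD(H)$ in $\Dieu$, and the composite $Y\to\ol{\Free(Y)}\to\DD(\Free(Y))$ is an equivalence.

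\subsection{The structure theorem}

\begin{lem}\label{lem:deloop}
For $H\in\Hopf$, the pushout square that defines $\Sigma H$ is a pullback square in $\Coalg$, and therefore in $\Hopf$.
\end{lem}

\begin{proof}
Let $H\to H^\bullet$ be the \v Cech conerve of $H\to S$ in $\Hopf$. Its $k$th tensor power is the Amitsur complex of the ring map $H^{\otimes k}\to S$. The fiber of the map from $H^{\otimes k}$ to the $n$th partial totalization is the $(n+1)$st tensor power, over $H^{\otimes k}$, of the augmentation ideal \cite[Proposition 2.14]{mnn}, so it is $(n+1)$-connective. Thus $H^{\otimes k}\simeq\Tot\big((H^\bullet)^{\otimes k}\big)$. The same holds for the natural retract $\ol H^{\otimes k}$. By Lemma \ref{lem:limits},
$$\Map_{\Coalg}(Y,\ol H)\simeq\Tot\Map_{\Coalg}(Y,\ol{H^\bullet})$$
for every coalgebra $Y$.

The functor $\Map_{\Coalg}(Y,\ol{(-)})$ on the additive $\infty$-category $\Hopf$ preserves finite products, so it lifts to connective spectra. In additive notation, $H^n$ is the cofiber of the sum map $H^{\oplus(n+1)}\to H$, that is, $\Sigma H$ tensored with $\ker(\ZZ^{n+1}\to\ZZ)$. The conormalization of this cosimplicial abelian group is $\ZZ$ in degree $1$. The totalization above therefore agrees with its first stage $\Tot_1$, which is $\Omega\Map_{\Coalg}(Y,\ol{\Sigma H})$.
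\end{proof}

\begin{prop}\label{prop:compare}
If $Y$ is a coalgebra of finite dimension and $H\in\Hopf$, then the natural map
$$u_H:\Map_{\Coalg}(Y,\ol H)\to\Map_{\Dieu}(Y,\DD(H))$$
is an equivalence.
\end{prop}

\begin{proof}
Let $Y$ have dimension $\leq d$. The coalgebra $\ol{\Sigma^nH}$ is $(n+1)$-connective. By Theorem \ref{thm:range}(2), Lemma \ref{lem:hurewicz}(1) and (\ref{eqn:map}), the map $u_{\Sigma^nH}$ is $(2n-d-1)$-connective. By Lemma \ref{lem:deloop}, $u_H\simeq\Omega^nu_{\Sigma^nH}$. Hence $u_H$ is $(n-d-1)$-connective for every $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:A}]
Fix $H\in\Hopf$. By Lemma \ref{lem:deloop}, the spaces $\Map_{\Hopf}(H',\Sigma^nH)$ form a spectrum for each $H'$, and $\DD$ maps this spectrum to $\map_{\Dieu}(\DD(H'),\DD(H))$. Let $\Theta(H')$ be the fiber. The functor $\Theta$ carries colimits to limits. By Proposition \ref{prop:compare}, it vanishes on $\Free(Y)$ whenever $Y$ has finite dimension.

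Starting from any $H_1\in\Hopf$, we construct a sequence $H_1\to H_2\to\cdots$ in which $\DD(H_c)$ is $c$-connective. Given $H_c$, choose $Y_c\to\DD(H_c)$ as in Lemma \ref{lem:cells}. Since $c\leq2c-1$, Theorem \ref{thm:range}(1) makes $Y_c$ into a coalgebra. By Proposition \ref{prop:compare}, the chosen map is realized by a map $\Free(Y_c)\to H_c$. Let $H_{c+1}$ be its cofiber. Then $\Theta(H_{c+1})\simeq\Theta(H_c)$. The colimit of the sequence has no indecomposables, so it is $S$, and
$$\Theta(H_1)\simeq\lim_c\Theta(H_c)\simeq\Theta(S)=0.$$
Thus $\DD$ is fully faithful.

The essential image of $\DD$ is therefore closed under colimits. By Theorem \ref{thm:range}(1), it contains every Dieudonn\'e spectrum that is a wedge of $c$-spheres for some $c\geq1$. Let $M_1\in\Dieu$ be $1$-connective. Lemma \ref{lem:cells} gives cofiber sequences $Y_c\to M_c\to M_{c+1}$, with $M_c$ being $c$-connective and $Y_c$ a wedge of $c$-spheres. Put $N_c=\fib(M_1\to M_{c+1})$. Then $N_1=Y_1$, and $N_{c+1}$ is the cofiber of a map $\Sigma^{-1}Y_{c+1}\to N_c$. Every $N_c$ thus lies in the essential image, and so does $\colim N_c\simeq M_1$.
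\end{proof}

\begin{notn}
We write $\HH$ for the inverse of $\DD$.
\end{notn}

\subsection{Examples}\label{subsec:ex-hopf}

Let $X$ and $X'$ be $1$-connective spectra.

\subsubsection{Additive groups}
Give $X$ the zero comultiplication. Then $\HH(X,0)=\Free(X)$ is $\Sym(X)$ with $X$ primitive.

\subsubsection{Group rings}
On the coalgebras $\Sigma^\infty_+T$, the map $\psi_p$ is naturally homotopic to the completion map $\mathrm{can}$. Indeed, a natural transformation out of $\Sigma^\infty_+$ is determined by its value at a point, where both maps are the unit. It follows that $\HH(X,\mathrm{can})=S[\Omega^\infty X]$. By (\ref{eqn:map}),
$$\Map_{\Hopf}\big(S[\Omega^\infty X],S[\Omega^\infty X']\big)\simeq\Map(X,X')\times\Omega\Map\big(X,(X')^\wedge\big).$$

\subsubsection{One generator}
For $n\geq1$, a Dieudonn\'e structure on $S^n$ is an element $\lambda$ of $\pi_n((S^n)^\wedge)=\widehat\ZZ$, and each of them comes from a coalgebra by Theorem \ref{thm:range}(1). The abelian Hopf algebras with underlying augmented algebra $\Sym(S^n)$ are therefore classified by $\widehat\ZZ$. The values $\lambda=0$ and $\lambda=1$ give the additive group and $S[\Omega^\infty S^n]$.

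\section{Abelian Hopf-Galois extensions}

Theorem \ref{thm:A} allows us to desuspend a simply connected abelian Hopf algebra, and the desuspension turns out to corepresent its Galois extensions.

\subsection{Classification}

The next result is a form of Koszul duality. For the differential graded counterpart, see \cite[\S3.2]{hess} and \cite{berglund-hess}.

\begin{prop}\label{prop:torsors}
Let $R$ be a connected augmented commutative ring spectrum, and let $H=\Sigma R$, with the cogroup structure given by the \v Cech conerve of $R\to S$. For every connective $A$, sending $R\to A$ to $A\otimes_RS$ defines an equivalence $\Map_{\CAlg}(R,A)\simeq\Gal_H(A)$.
\end{prop}

\begin{proof}
Base change sends $R$-modules to descent data, i.e., to cosimplicial $H^{\otimes\bullet}$-modules $N^\bullet$ whose structure maps are base changes. Its right adjoint is $\Tot$. For an $R$-module $N$, the fiber of the map to the $n$th partial totalization is $N\otimes_R\ol R^{\otimes_R(n+1)}$. The unit is thus an equivalence when $N$ is bounded below.

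Let $N^\bullet$ be a descent datum with $N^0$ being $k$-connective. The fiber of $\Tot_nN^\bullet\to\Tot_{n-1}N^\bullet$ is $\Sigma^{-n}N^0\otimes\ol H^{\otimes n}$, which is $(k+n)$-connective. Hence $\Tot N^\bullet$ is $k$-connective, with $\pi_k\Tot N^\bullet\cong\pi_kN^0$. In particular $\Tot$ is conservative on bounded below descent data. The adjunction therefore restricts to a symmetric monoidal equivalence on connective objects.

Passing to commutative algebras, we find that $A\mapsto A\otimes_RS$ is an equivalence from connective commutative $R$-algebras to connective $H$-comodule algebras, with inverse $B\mapsto B^{hco\,H}$. The Galois map of $B=A\otimes_RS$ is the equivalence $B\otimes_AB\simeq A\otimes_RS\otimes_RS\simeq B\otimes H$. Now take fibers over $A\in\CAlg$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
The $1$-connective Dieudonn\'e spectra form a presentable $\infty$-category, and $\HH$, viewed as a functor from it to $\CAlg$, preserves colimits. Let $\WW$ be the right adjoint.

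If $H$ is simply connected, then $H\simeq\Sigma R$ in $\Hopf$, where $R=\HH(\Sigma^{-1}\DD(H))$. An object of an additive $\infty$-category has a unique cogroup structure, so the cogroup structure of $H$ is the one in Proposition \ref{prop:torsors}. Consequently
$$\Gal_H(A)\simeq\Map_{\CAlg}(R,A)\simeq\Map_{\Dieu}\big(\Sigma^{-1}\DD(H),\WW(A)\big).$$

Let $T$ be the fiber of $S\to S_{\mathbb Q}$. Then $X^\wedge=\map(T,X)$, so a Dieudonn\'e structure on $X$ is a map $T\otimes X\to X$. The free Dieudonn\'e spectrum on $S^3$ is therefore
$$U=\bigoplus_{k\geq0}\Sigma^3T^{\otimes k}\simeq S^3\oplus\bigoplus_{k\geq1}\Sigma^3T.$$
It is $2$-connective and has dimension $\leq3$, so it underlies a coalgebra by Theorem \ref{thm:range}(1). Hence $\HH(U)\simeq\Sym(U)$ as an algebra, and
$$\Omega^{\infty+3}\WW(A)\simeq\Map_{\CAlg}(\HH(U),A)\simeq\Map(U,A)\simeq\Omega^{\infty+3}\Big(A\times\prod_{k\geq1}A^\wedge\Big).\qedhere$$
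\end{proof}

Equivalently, $\Gal_H(A)\simeq\Map_{\Hopf}(H,H_A)$, where $H_A=\HH(\Sigma\WW(A))$. For this class of extensions, $H_A$ plays the role of the absolute Galois group of $A$.

\subsection{Thom spectra}

Fix a prime $p$. We first show that torsion-free homology forces $\psi_p$ to be invertible, and then that an invertible $\psi_p$ can be untwisted over $E$. The second step is inspired by the role of $\ol\FF_p$ in the work of Mandell \cite{mandell} and Yuan \cite{yuan}.

\begin{prop}\label{prop:invertible}
Let $H\in\Hopf$ and $M=\DD(H)^\wedge_p$. Suppose that the mod $p$ homology of $H$ has finite type and trivial Bockstein. Then each $\pi_nM$ is a finitely generated $\ZZ_p$-module, and $\psi_p:M\to M$ is an equivalence.
\end{prop}

\begin{proof}
By the bar spectral sequence, each $\Sigma^nH$ has mod $p$ homology of finite type. So does $Q(H)$, which gives the first claim.

By Fitting's lemma, $\pi_nM$ is the sum of a part on which $\psi_p$ is invertible and a part on which it is topologically nilpotent. Let $M'$ be the limit of $\cdots\to M\to M$ along $\psi_p$. Its homotopy groups are the invertible parts. The composite $M'\to M\to M[\psi_p^{-1}]^\wedge_p$ is an equivalence of spectra with an endomorphism. Thus $M\simeq M'\oplus M''$ in $\Dieu$, with $\psi_p$ topologically nilpotent on $\pi_*M''$. The map $H\to\HH(M)$ is a mod $p$ equivalence by Lemma \ref{lem:hurewicz}(3), so the retract $\HH(M'')$ of $\HH(M)$ has trivial Bockstein.

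Suppose that $M''\neq0$, and let $\pi_nM''$ be its lowest nonzero homotopy group. Choose a surjection $\pi_nM''\to\FF_p$ that kills the image of $\psi_p$, and an element $x$ sent to $1$. By (\ref{eqn:map}), the surjection is realized by a map $M''\to(\Sigma^nH\FF_p,0)$ in $\Dieu$. By Lemma \ref{lem:hurewicz}(1), $x$ lifts to the augmentation ideal of $\HH(M'')$. We obtain algebra maps
$$\Sym(S^n)\to\HH(M'')\to\Sym(\Sigma^nH\FF_p)$$
whose composite is induced by the unit $S^n\to\Sigma^nH\FF_p$. The unit acquires an $H\FF_p$-linear retraction after tensoring with $H\FF_p$, so the composite is injective on mod $p$ homology. Hence $\Sym(S^n)$ has trivial Bockstein. But its summand $((S^n)^{\otimes p})_{h\Sigma_p}$ has nontrivial Bockstein, a contradiction.
\end{proof}

The tower $E_1\to E_2\to\cdots$ of the introduction is obtained by lifting irreducible polynomials over finite fields and applying \cite[Theorem 7.5.0.6]{lurie-ha}. Each $E_m$ is a finite free $S_{(p)}$-module. The ring $O=\pi_0E$ is flat over $\ZZ$, and $O/p=\ol\FF_p$.

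\begin{prop}\label{prop:untwist}
Let $R\in\Hopf$ and $N=\DD(R)$. Suppose that each $\pi_n(N/p)$ is finite and that $\psi_p$ acts invertibly on it. Then there exist a connective spectrum $Y$ and a map of augmented commutative $E$-algebras $E[\Omega^\infty Y]\to E\otimes R$ that induces a mod $p$ equivalence $E\otimes Y\to E\otimes N$ on indecomposables.
\end{prop}

\begin{proof}
Let $Z_m$ be the $S_{(p)}$-linear dual of $E_m$. Forgetting its counit, we regard it as an object of $\Coalg$ of dimension $\leq1$. On $\pi_0(Z_m)/p$, the operator $\psi_p$ is the transpose of the Frobenius of $\pi_0(E_m)/p$. To see this, note that by the definition of $\psi_p$, the elements $(\psi_pz)^{\otimes p}$ and $\delta_p(z)$ agree in the Tate cohomology group $\widehat H^0\big(C_p;(\pi_0(Z_m)/p)^{\otimes p}\big)$. Pairing with $a^{\otimes p}$ gives $\langle a,\psi_pz\rangle=\langle a^p,z\rangle$ in $\FF_p$.

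Put $Y_m=\map_{\Dieu}(Z_m,N)$ and $Y=\colim Y_m$. These spectra are connective by (\ref{eqn:map}), since $\map(Z_m,N)$ is connective and $\map(Z_m,N^\wedge)=E_m\otimes N^\wedge_p$ is $1$-connective. Forgetting $\psi$ and localizing at $p$ gives a map $\iota:Y\to E\otimes N$.

By Proposition \ref{prop:compare}, $\Omega^\infty Y_m\simeq\Map_{\Coalg}(Z_m,\ol R)$. The equivalence is natural in $R$, so it respects the $E_\infty$-group structures, the one on the right being convolution. A point $g$ determines a counital coalgebra map $1+g:Z_m\to R_{(p)}$, and hence a point of $\Omega^\infty(E_m\otimes R)$. Convolution corresponds to the multiplication of $E_m\otimes R$. We thus obtain a map of $E_\infty$-monoids from $\Omega^\infty Y$ to the multiplicative monoid $\Omega^\infty(E\otimes R)$, and so an algebra map
$$\theta:E[\Omega^\infty Y]\to E\otimes R.$$
This construction is natural in all $R\in\Hopf$. Applying it to $R\to S$ shows that $\theta$ respects augmentations.

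On indecomposables, $\theta$ is the $E$-linear extension of a map $Y\to E\otimes N$, natural in $R$. On underlying spaces, this map sends $g$ to its image under $\ol R\to N$, just as $\iota$ does. A natural transformation between additive functors from $\Hopf$ to connective spectra is determined by its effect on underlying spaces. The map is therefore $\iota$.

It remains to compute mod $p$. Let $P=\pi_n(N/p)$, a finite group killed by $p^2$. By (\ref{eqn:map}), $\iota$ identifies $Y/p$ with the fiber of a self-map of $E\otimes N/p$ that induces
$$\phi=1\otimes\psi_p-\sigma\otimes1:O\otimes P\to O\otimes P,$$
where $\sigma$ is an additive endomorphism of $O/p^2$ lifting the Frobenius of $\ol\FF_p$. It suffices to show that $\phi$ is onto and that $O\otimes\ker\phi\to O\otimes P$ is bijective. Using the sequence $0\to pP\to P\to P/p\to0$, we may assume that $pP=0$. Then $\sigma\otimes\psi_p^{-1}$ is a bijective, Frobenius-semilinear operator on a finite-dimensional $\ol\FF_p$-vector space. By Lang's theorem it fixes a basis, and both assertions follow.
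\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Write $H=\Sigma R$ with $R\in\Hopf$, and $B=A\otimes_RS$ as in Proposition \ref{prop:torsors}. By Proposition \ref{prop:invertible}, $R$ satisfies the hypotheses of Proposition \ref{prop:untwist}. Let $\theta:E[\Gamma]\to E\otimes R$ be the resulting map, where $\Gamma=\Omega^\infty Y$, and put $G=B\Gamma$. The suspension of $\theta$ is a map of Hopf algebras $E[G]\to E\otimes H$. It is a mod $p$ equivalence by Lemma \ref{lem:hurewicz}(3).

Consider the map of connective $E\otimes R$-algebras
$$(E\otimes R)\otimes_{E[\Gamma]}E\to E.$$
Its base change along $E\otimes R\to E$ is $E[G]\to E\otimes H$, so it is a mod $p$ equivalence by Lemma \ref{lem:hurewicz}(2). Base change along $E\otimes R\to E\otimes A$ now gives a mod $p$ equivalence
$$(E\otimes A)\otimes_{E[\Gamma]}E\to E\otimes B.$$
The source is the Thom spectrum of the delooping $f:G\to BGL_1(E\otimes A)$ of $\Gamma\to GL_1(E\otimes A)$ \cite{abghr}. The map respects coactions because it extends to the \v Cech conerves of $E[\Gamma]\to E$ and $E\otimes R\to E$.

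Finally, suppose that $A=S$. There is only one ring map $R\to H\ZZ$, so $H\ZZ\otimes B\simeq H\ZZ\otimes_RS\simeq H\ZZ\otimes H$.
\end{proof}

\subsection{Examples}

In each case we consider the trivial extension $S\to H$.

\subsubsection{Forms of a group ring}
For $\lambda\in\widehat\ZZ^\times$, let $H=\HH(\Sigma^2H\ZZ,\lambda)$. Proposition \ref{prop:untwist} applies to its desuspension at every prime, with $Y^\wedge_p\simeq\Sigma H\ZZ_p$. Thus $E\otimes H$ agrees with $E[\mathbb CP^\infty]$ after $p$-completion. By Theorem \ref{thm:A}, these uncountably many abelian Hopf algebras are pairwise inequivalent, and only the one with $\lambda=1$ is a group ring.

\subsubsection{Torsion}
Let $H=\Sym(\Sigma^2H\FF_p)$. If $E\otimes H$ were $p$-adically equivalent to $E[G]$, then comparison of indecomposables would show that $G$ is $p$-adically $K(\FF_p,2)$. The degree $2$ generator of the mod $p$ homology ring is nilpotent for $K(\FF_p,2)$, but not for $H$. Theorem \ref{thm:C} therefore fails without its homological hypothesis.

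\subsubsection{A nonabelian Hopf algebra}
Let $S[t]=\Sigma^\infty_+\mathbb N$, augmented by $t\mapsto0$, and let $H=\Sigma^2S[t]$. Its homology is the divided power algebra on a class of degree $2$, and its cohomology is a polynomial ring on a class $y$. The grading by powers of $t$ splits $H$ as $\bigoplus_kS^{2k}$, so all positive-degree Steenrod operations vanish. In the mod $p$ cohomology of a space, however, $y^p$ is a Steenrod operation on $y$. Thus Theorem \ref{thm:C} also fails for Hopf algebras that are not abelian.

\section{Appendix: partition complexes and the Segal conjecture}

We prove Proposition \ref{prop:estimate}. Fix a prime $p$.

\subsection{Smash powers}

If a finite group $D$ acts on a finite set $I$, let $X^{\wedge I}$ denote the genuine $D$-spectrum obtained as the smash power of a cofibrant orthogonal spectrum $X$. When the action is free, the diagonal gives an equivalence $X^{\wedge I/D}\simeq\Phi^D(X^{\wedge I})$ \cite[Proposition B.209]{hhr}. By naturality, it is equivariant for the Weyl group of $D$ in the symmetric group of $I$.

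For a $p$-group $D$, call a genuine $D$-spectrum $Z$ \emph{$D$-good} if $Z^D\to Z^{hD}$ is a mod $p$ equivalence. These spectra form a thick subcategory. A spectrum induced from a $D'$-good spectrum, where $D'\subset D$, is $D$-good.

Bergsaker and Rognes prove that $X^{\wedge D}$ is $D$-good if $X$ is bounded below with mod $p$ homology of finite type \cite[Theorem 1.1]{bergsaker-rognes}. We need this without the finite type hypothesis, as conjectured in \cite{nikolaus-icm}. We claim no priority for the extension, in view of Nikolaus's recent work on the generalized Segal conjecture \cite{nikolaus-segal}. For completeness we deduce it from \cite{bergsaker-rognes}, adapting the argument given for $C_p$ in \cite[Theorem III.1.7]{ns}.

\begin{lem}\label{lem:segal}
If $D$ is a finite $p$-group and $X$ is bounded below, then $X^{\wedge D}$ is $D$-good.
\end{lem}

\begin{proof}
We use induction on $|D|$. Let $F(X)$ be the fiber of $(X^{\wedge D})^D\to(X^{\wedge D})^{hD}$, reduced mod $p$. A cofiber sequence $X'\to X\to X''$ gives a finite filtration of $X^{\wedge D}$ with associated graded $(X'\oplus X'')^{\wedge D}$. Its mixed terms are induced from smash powers for proper subgroups, so $F$ is exact. As $F(X)$ is killed by $p^2$, it suffices to show that $F(X/p)=0$.

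Next, $F(X)\simeq\lim F(\tau_{\leq k}X)$. For the homotopy fixed points this holds because they commute with limits. The genuine fixed points are a finite extension of homotopy orbits of smash powers of $X$, and for these it holds by connectivity. Since the homotopy groups of $X/p$ are killed by $p^2$, we are reduced to the case in which $X$ is a sum of copies of $H\FF_p$.

Let $Z=(H\FF_p)^{\wedge D}$. Expanding the smash power writes $X^{\wedge D}$ as a finite sum of spectra induced from $D'$-spectra of the form $\bigoplus_IZ$, for subgroups $D'$ and sets $I$. So it is enough to see that $\bigoplus_IZ$ is $D'$-good. We have
$$\Big(\bigoplus_IZ\Big)^{hD'}\simeq\lim_k\bigoplus_I(\tau_{\leq k}Z)^{hD'}.$$
The groups $\pi_i(\tau_{\leq k}Z)^{hD'}$ and $\pi_iZ^{D'}$ are finite $p$-groups. By \cite[Theorem 1.1]{bergsaker-rognes}, the latter is the inverse limit of the former. A tower of finite groups with finite limit is pro-isomorphic to that limit, and this property is preserved by $\bigoplus_I$. The displayed spectrum is therefore $\bigoplus_IZ^{D'}=(\bigoplus_IZ)^{D'}$.
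\end{proof}

\subsection{Fixed points of partition complexes}

The next lemma is known \cite{adl}, \cite{arone-brantner}. We include a proof of the form that we use. Let $W(D)$ denote the Weyl group of a subgroup $D\subset\Sigma_n$.

\begin{lem}\label{lem:fixed}
Let $D\subset\Sigma_n$ be a $p$-subgroup. Then $K_n^D$ is acyclic unless $D\cong\FF_p^j$ and $D$ acts freely on $\underline n$. In that case, with $n=mp^j$,
$$\widetilde H_*(K_n^D;\FF_p)\cong\operatorname{Ind}_{\Sigma_m\times GL_j(\FF_p)}^{W(D)}\big(\widetilde H_*(K_m;\FF_p)\otimes\mathrm{St}_j\big).$$
Here $\mathrm{St}_j$ is the Steinberg module, placed in degree $j$, and $GL_j(\FF_p)$ acts trivially on $K_m$ and on $\underline n/D$.
\end{lem}

\begin{proof}
Let $x\neq\hat0,\hat1$ be an element of a finite lattice $L$. Bj\"orner and Walker \cite{bjorner-walker} prove that removing $\hat0$, $\hat1$ and all complements of $x$ from $L$ leaves a contractible poset. If the complements $y$ form an antichain, then discarding the chains that miss them gives a quasi-isomorphism of reduced chain complexes
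\begin{equation}\label{eqn:bw}
\widetilde C_*K(L)\to\bigoplus_y\widetilde C_*K([\hat0,y])\otimes\widetilde C_*K([y,\hat1]).
\end{equation}
It is equivariant for the automorphisms fixing $x$, and it holds trivially for $x=\hat0,\hat1$.

Take $L=\Pi_n^D$, and let $x$ be the partition into $D$-orbits. An invariant partition $y$ is a complement of $x$ exactly when every orbit maps bijectively to the set of blocks of $y$. The complements thus form an antichain. Given one, we can write $\underline n=\underline m\times D/D_0$, with $y$ the partition into fibers of the second projection. Then $[\hat0,y]\cong\Pi_m$, while $[y,\hat1]$ is the lattice of subgroups between $D_0$ and $D$.

If $D_0$ does not contain the Frattini subgroup $D_1$ of $D$, then $D_0D_1$ lies strictly between $D_0$ and $D$ and has no complement. By (\ref{eqn:bw}), $K([y,\hat1])$ is then acyclic. If $D_0$ contains $D_1$, it is normal and so acts trivially on $\underline n$. Then $D_0=D_1=1$, and $D$ is elementary abelian and acts freely.

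In that last case the normalizer $(D\wr\Sigma_m)\rtimes GL(D)$ of $D$ permutes the complements transitively, and the stabilizer of $y$ in $W(D)$ is $\Sigma_m\times GL(D)$. The homology of $K([y,\hat1])$ is $\mathrm{St}_j$ by the Solomon-Tits theorem. Now apply (\ref{eqn:bw}).
\end{proof}

\subsection{The connectivity estimate}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
Let $Z$ be the genuine $\Sigma_n$-spectrum of maps from $K_n'$ to $X^{\wedge\underline n}$, so that $L_n(X)=Z^{h\Sigma_n}$. The complex $K_2'$ is contractible, and $K_n'$ has dimension $n-1$ for $n\geq3$. The underlying spectrum of $Z$, and hence $Z_{h\Sigma_n}$, is therefore $(nc-n+1)$-connective. In particular it is $(2c-2)$-connective.

The Tate construction $Z^{t\Sigma_n}$ is the limit of the spectra $(\tau_{\leq k}Z)^{t\Sigma_n}$ \cite[Lemma I.2.6]{ns}, each of which is killed by a power of $n!$. It is thus the product of its $p$-completions, and its connectivity can be tested mod $p$. By the norm cofiber sequence, it suffices to prove that $(Z/p)^{h\Sigma_n}$ is $(2c-2)$-connective for each $p$.

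Let $D\subset\Sigma_n$ be a $p$-subgroup. If $D\neq1$, then $(K_n')^D=K_n^D$ unless $n=p$. By Lemma \ref{lem:fixed}, the fixed points of $K_n'$ are acyclic for every $p$-subgroup that does not act freely on $\underline n$. The finite $D$-spectrum $\Sigma^\infty K_n'$ and its dual therefore lie in the thick subcategory generated by the orbits $D/D'_+$ with $D'$ acting freely on $\underline n$. For such $D'$, the restriction of $X^{\wedge\underline n}$ is $(X^{\wedge\underline n/D'})^{\wedge D'}$. By Lemma \ref{lem:segal}, $Z$ is $D$-good.

Let $\mathcal P$ be the family of $p$-subgroups, and let $Z^h$ be the Borel completion of $Z/p$. We have just shown that $E\mathcal P_+\wedge Z/p\simeq E\mathcal P_+\wedge Z^h$. The transfer exhibits $Z^h$ as a retract of $(\Sigma_n/P)_+\wedge Z^h$, with $P$ a Sylow $p$-subgroup, so $E\mathcal P_+\wedge Z^h\simeq Z^h$. Hence
$$(Z/p)^{h\Sigma_n}\simeq(E\mathcal P_+\wedge Z/p)^{\Sigma_n}.$$
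By isotropy separation, this spectrum has a finite filtration with quotients $(\Phi^DZ)_{hW(D)}/p$, one for each conjugacy class in $\mathcal P$.

By Lemma \ref{lem:fixed}, only the freely acting subgroups $D\cong\FF_p^j$ contribute. For these, with $n=mp^j$,
$$\Phi^DZ\simeq\map\big((K_n')^D,X^{\otimes m}\big).$$
This is bounded below, so it is enough to show that its homotopy orbits have no mod $p$ homology below degree $2c-2$. We use the homotopy orbit spectral sequence. The case $j=0$ was settled above, and three cases remain.
\begin{enumerate}
\item If $j=1$ and $m\geq2$, the mod $p$ homology of $K_n^D$ vanishes above degree $m$. The homology of $\Phi^DZ$ then vanishes below degree $m(c-1)\geq2c-2$.
\item If $j=m=1$, then $W(D)=\FF_p^\times$ has order prime to $p$ and acts trivially on the homology of $X$. The space $(K_p')^D$ is the mapping cone of $W(D)_+\wedge S^1\to S^1$, whose reduced homology is the augmentation ideal of $\FF_p[W(D)]$. The $E^2$-term vanishes.
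\item If $j\geq2$, then $\mathrm{St}_j$ and its dual are nontrivial, simple, projective $\FF_p[GL_j(\FF_p)]$-modules, so they have no group homology. The group $GL_j(\FF_p)$ acts trivially on the homology of $K_m$ and of $X^{\otimes m}$. By Shapiro's lemma the $E^2$-term vanishes again.\qedhere
\end{enumerate}
\end{proof}

\end{document}
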